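\documentclass[11pt,a4paper,leqno]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=2.6cm]{geometry}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\E}{\mathbb E}
\newcommand{\cD}{\mathcal D}
\newcommand{\eps}{\varepsilon}
\DeclareMathOperator{\ent}{Ent}
\DeclareMathOperator{\var}{Var}
\DeclareMathOperator{\cov}{Cov}
\DeclareMathOperator{\artanh}{artanh}

\title{The sharp log-Sobolev constant of near critical Ising models\\ above four dimensions}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We find the order of the log-Sobolev constant of the Ising model on $\Z^d$ for every $d>4$ and every $\beta\le\beta_c$.
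On any set of $L^d$ sites, with any boundary condition and external field, it is at least $c(\beta_c-\beta+L^{-2})$,
and this order is attained on cubes with free boundary condition. The dynamical critical exponent is thus $z=2$.
This follows from a bound for general ferromagnets that removes the amplitude of the susceptibility from the exponent
in a theorem of Bauerschmidt and Dagallier. The same bound gives the optimal order $n^{-1/2}$ for the critical model
on random regular graphs with $n$ vertices.

The proof averages the linearised Polchinski flow over Brownian bridges. The average is controlled by a version of
Aizenman's tree diagram bound for external fields of arbitrary sign, which we derive from Weitz's recursion,
the Schwarzian derivative, and the Ding--Song--Sun inequality.
\end{abstract}

\section{Main result and proof}

\subsection{Main result}

Let $J=(J_{xy})$ be a symmetric matrix indexed by a finite set $\Lambda$, with nonnegative entries, zero diagonal,
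and row sums at most $1$. The last condition only fixes the unit of temperature. For $\beta\ge0$ and $h\in\R^\Lambda$,
the Ising measure on $\{\pm1\}^\Lambda$ is
\begin{equation}
 \mu_{\beta,h}(\sigma)\propto e^{\frac\beta2(\sigma,J\sigma)+(h,\sigma)}.
\end{equation}
Boundary conditions are included in $h$. Write $\sigma^x$ for $\sigma$ with the spin at $x$ reversed, and
$\ent_\mu F=\E_\mu[F\log F]-\E_\mu F\log\E_\mu F$. As in \cite{BD}, the log-Sobolev constant $\gamma_{\beta,h}$ is the
best constant in
\begin{equation}
 \ent_{\mu_{\beta,h}}F\le\frac2{\gamma_{\beta,h}}\cD_{\mu_{\beta,h}}(\sqrt F)\quad(F\ge0),\qquad
 \cD_\mu(F)=\frac12\sum_{x}\E_\mu\big[(F(\sigma)-F(\sigma^x))^2\big].
\end{equation}
For a matrix $M$, let $\|M\|$ be its operator norm on $\ell^2$ and let
$\|M\|_{(p)}=\max_x(\sum_y|M_{xy}|^p)^{1/p}$. Inequalities between matrices or vectors are entrywise.
The zero-field two-point function and susceptibility are
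\begin{equation}
 G_s(x,y)=\E_{\mu_{s,0}}[\sigma_x\sigma_y],\qquad \chi_s=\|G_s\|_{(1)}.
\end{equation}
We work under the mean-field bound, for some $\beta_*>\beta$ and $D>0$:
\begin{equation}\label{e:MF}
 \chi_s\le\bar\chi_s:=\frac D{\beta_*-s}\qquad(0\le s\le\beta).
\end{equation}
Our error term measures the tail of the bubble diagram:
\begin{equation}\label{e:eta}
 \eta_s=\min\Big\{\bar\chi_s^{-1/4}\|G^{(1)}\|_{(1)}+\|G^{(2)}\|_{(2)}\;:\;G^{(1)},G^{(2)}\ge0,\ G_s\le G^{(1)}+G^{(2)}\Big\}.
\end{equation}

\begin{theorem}\label{t:main}
Assume \eqref{e:MF}. There is a constant $C$, depending only on $D$, such that for all $h\in\R^\Lambda$,
\begin{equation}\label{e:main}
 \frac1{\gamma_{\beta,h}}\le\frac C{\beta_*-\beta}\exp\Big(C\int_0^\beta\frac{\eta_s+\sqrt{\eta_s}}{\beta_*-s}\,ds\Big).
\end{equation}
In particular, if $\|G_\beta\|_{(p)}\le B$ for some $p\in[1,2)$, then
\begin{equation}\label{e:mainp}
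 \frac1{\gamma_{\beta,h}}\le\frac{C(D,B,p)}{\beta_*-\beta}.
\end{equation}
\end{theorem}

The bound \eqref{e:mainp} cannot be improved when \eqref{e:MF} gives the true order of $\|G_\beta\|$.
Indeed, the log-Sobolev inequality implies the Poincar\'e inequality $\var F\le\gamma^{-1}\cD(F)$, and linear test functions give
\begin{equation}\label{e:lower}
 \frac1{\gamma_{\beta,0}}\ge\frac12\|G_\beta\|.
\end{equation}

Bauerschmidt and Dagallier \cite{BD} proved, in a slightly different normalisation, that
$1/\gamma_{\beta,h}\le\frac12+\int_0^\beta\exp(2\int_0^t\chi_s\,ds)\,dt$.
Under the mean-field bound this gives the power $2D-1$ of the inverse distance to the critical point.
They noted that on $\Z^d$, $d>4$, this is not the expected exponent, which is $1$.
In \eqref{e:mainp} the exponent is $1$ whatever the value of $D$, and we obtain the expected result.

\begin{corollary}\label{c:Zd}
Let $d>4$, let $J_{xy}=1/(2d)$ for nearest neighbours of $\Z^d$ and $J_{xy}=0$ otherwise, and let $\beta_c$ be the critical point.
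There are $c,C>0$, depending only on $d$, such that for every finite $\Lambda\subset\Z^d$, with $L=|\Lambda|^{1/d}$,
every $\beta\le\beta_c$ and every $h\in\R^\Lambda$,
\begin{equation}
 \gamma_{\beta,h}\ge c\,(\beta_c-\beta+L^{-2}).
\end{equation}
If $\Lambda$ is a cube, then also $\gamma_{\beta,0}\le C(\beta_c-\beta+L^{-2})$.
Both bounds hold for the spectral gap as well.
\end{corollary}

For bounded $h$, the form $\cD$ is comparable to that of the heat-bath dynamics with rate one at each site,
whose mixing time is $O(\gamma^{-1}\log|\Lambda|)$ by \cite{DSC}. So a critical cube in $d>4$ mixes in time $O(L^2\log L)$
under every boundary condition. Theorem~\ref{t:main} uses no lattice structure, and it also applies to expanders.

\begin{corollary}\label{c:exp}
Let $A$ be the adjacency matrix of a $\Delta$-regular graph on $n$ vertices, $\Delta\ge3$. Assume that all eigenvalues of $A$
but one have modulus at most $\Delta-\rho$, where $\rho>0$. Let $J=A/\Delta$ and $\beta_c=\Delta\artanh\frac1{\Delta-1}$.
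Then for all $\beta\le\beta_c$ and all $h$,
\begin{equation}
 \gamma_{\beta,h}\ge c(\Delta,\rho)\,(\beta_c-\beta+n^{-1/2}).
\end{equation}
\end{corollary}

Random regular graphs satisfy the hypothesis with high probability \cite{Fri}. Their critical mixing time is therefore
$O(\sqrt n\log n)$, which matches the lower bound of order $\sqrt n$ of Prodromidis and Sly \cite{PS26} up to the logarithm.

Polynomial mixing at the critical point was proved by Lubetzky and Sly \cite{LS} on $\Z^2$ and in \cite{BD} on $\Z^d$, $d>4$.
For graphs of maximal degree $\Delta$ at the tree threshold it was proved in \cite{CCYZ,PS24}. The best bound we know there is
$O(n^{1+2/(\Delta-2)}\log n)$, see \cite{CCYZ,Pei}. Apart from \cite{LS}, these results integrate a covariance bound that is uniform
in the external field, along the Polchinski flow \cite{BB,BBD} or the equivalent stochastic localisation \cite{CE}.
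The amplitude of the susceptibility then enters the exponent. To our knowledge, the optimal exponent was not known on $\Z^d$ for any $d$.

\begin{remark}
We obtain nothing new in $d=3,4$. There the bubble diagram diverges \cite{DCP}, \eqref{e:MF} is not expected to hold uniformly,
and we do not know a polynomial bound at $\beta_c$. Corollary~\ref{c:Zd} does not cover the torus, whose critical
relaxation time is expected to be of order $L^{d/2}$.
\end{remark}

\subsection{Proof of Theorem~\ref{t:main}}

As in \cite{BD}, we write $\mu_{\beta,h}$ as a mixture of Ising measures at higher temperature in a random field.
The loss in \cite{BD} comes from bounding the covariance of these measures by its value at zero field.
The random field is in fact rarely close to zero, and it lowers the covariance by a constant factor.
To use this for every test function, we condition on the two endpoints of the process. What remains is a Brownian bridge,
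that is, a Gaussian field with an arbitrary mean. Proposition~\ref{p:gauss} shows that such a field lowers the covariance to
the optimal value. It is proved in Section~\ref{s:gauss}, using the correlation inequalities of Section~\ref{s:corr}.

We use the following consequence of the FKG and Griffiths inequalities and of the Ding--Song--Sun inequality
\cite[Corollary~1.3]{DSS}. For the model with couplings $sJ$ restricted to any $V\subset\Lambda$, in any field,
\begin{equation}\label{e:DSS}
 0\le\cov(\sigma_x,\sigma_y)\le G_s(x,y)\qquad(x,y\in V).
\end{equation}

Until the end of Section~\ref{s:gauss}, constants $C$ depend only on $D$. Put $\delta=\beta_*-\beta$ and $K=J+2\,\mathrm{Id}$.
Then $K$ is positive definite, has nonnegative entries, and $\|K\|\le\|K\|_{(1)}\le3$.
For $t\in[0,\beta]$, let $m_t(\varphi)$ and $\Sigma_t(\varphi)$ be the mean and covariance of $\mu_{\beta-t,\varphi}$, and set
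\begin{equation}
 \Gamma_t(\varphi)=K^{1/2}\Sigma_t(\varphi)K^{1/2},\qquad X_t=\bar\chi_{\beta-t}=\frac D{t+\delta},\qquad \eps_t=\eta_{\beta-t}.
\end{equation}
By \eqref{e:DSS}, $\|\Gamma_t\|\le3X_t$. Since $G_s(x,x)=1$, we have $X_t\ge1$, $\beta_*\le D$ and $\eps_t\ge X_t^{-1/4}$.

\begin{proposition}\label{p:gauss}
Let $0<\tau\le t\le\beta$, let $g\in\R^\Lambda$, and let $\xi$ be centred Gaussian with covariance $\tau K$.
Then $\Gamma=\Gamma_t(g+\xi)$ satisfies
\begin{align}
 \|\E\Gamma\|&\le\frac1\tau+\frac C{\tau^2}\int_{t-\tau}^t\eps_v\,dv,\label{e:mean}\\
 \big\|\E\big[(\Gamma-\E\Gamma)^2\big]\big\|&\le CX_t^2\eps_t.\label{e:fluct}
\end{align}
\end{proposition}

The essential point is that the coefficient of $1/\tau$ in \eqref{e:mean} is $1$. For the field generated by stochastic localisation
itself, a bound of this kind holds for every measure, see Eldan \cite{Eld}. Here it is needed for every mean $g$, which requires
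the correlation inequalities.

\begin{proof}[Proof of Theorem~\ref{t:main}]
\emph{Step 1: decomposition of the entropy.} This step is standard \cite{BD,BBD,CE}.
Let $\sigma\sim\mu_{\beta,h}$, let $(B_t)$ be an independent Brownian motion with covariance $K$, and set
\[
 \varphi_t=h+tK\sigma+B_t\qquad(0\le t\le\beta).
\]
By Bayes' rule, and since $(\sigma,\sigma)$ is constant, the law of $\sigma$ given $(\varphi_u)_{u\le t}$ is $\mu_{\beta-t,\varphi_t}$.
Hence $(\varphi_t)$ is a diffusion with generator $\mathcal L_t=\frac12\Delta_K+(Km_t,\nabla)$, where
$\Delta_K=\sum_{x,y}K_{xy}\partial_x\partial_y$.
Let $F>0$ and $F_t(\varphi)=\E_{\mu_{\beta-t,\varphi}}F$. The function
$Z_t(\varphi)=\sum_\sigma e^{\frac{\beta-t}2(\sigma,K\sigma)+(\varphi,\sigma)}$ and the product $Z_tF_t$ are both annihilated by
$\partial_t+\frac12\Delta_K$. Differentiating, we find
\begin{equation}\label{e:pde}
 (\partial_t+\mathcal L_t)F_t=0,\qquad(\partial_t+\mathcal L_t)\nabla F_t=-\Sigma_tK\nabla F_t,\qquad
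 (\partial_t+\mathcal L_t)\Sigma_t=-\Sigma_tK\Sigma_t.
\end{equation}
With $N_t=K^{1/2}\nabla F_t(\varphi_t)$, It\^o's formula gives
\begin{equation}\label{e:ent}
 \ent_{\mu_{\beta,h}}F=\E\ent_{\mu_{0,\varphi_\beta}}F+\frac12\int_0^\beta\E\frac{\|N_t\|_2^2}{F_t(\varphi_t)}\,dt.
\end{equation}
The product measure $\mu_{0,\varphi}$ satisfies $\ent F\le\cD(\sqrt F)$, see \cite{DSC}.
For one spin with probabilities $p_\pm$, the Cauchy--Schwarz inequality gives
\[
 |\cov(F,\sigma)|=2p_+p_-|F_+-F_-|\le\big|\sqrt{F_+}-\sqrt{F_-}\big|\,(p_+F_++p_-F_-)^{1/2}.
\]
Averaging over the other spins and using Cauchy--Schwarz again, we get
$\|\nabla F_\beta(\varphi)\|_2^2\le2F_\beta(\varphi)\cD_{\mu_{0,\varphi}}(\sqrt F)$. As $\cD_\mu$ is linear in $\mu$,
\begin{equation}\label{e:product}
 \E\ent_{\mu_{0,\varphi_\beta}}F\le\cD_{\mu_{\beta,h}}(\sqrt F),\qquad
 \E\frac{\|N_\beta\|_2^2}{F_\beta(\varphi_\beta)}\le6\,\cD_{\mu_{\beta,h}}(\sqrt F).
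\end{equation}

\emph{Step 2: reduction to bridges.} Abbreviate $\Gamma_u=\Gamma_u(\varphi_u)$, and define the matrices $R_{t,u}$ by
$\partial_uR_{t,u}=R_{t,u}\Gamma_u$ and $R_{t,t}=\mathrm{Id}$. They describe the linearised flow, as in \cite{MS,BBD}.
By \eqref{e:pde}, $u\mapsto R_{t,u}N_u$ is a martingale, so $N_t=\E[R_{t,\beta}N_\beta\mid\varphi_t]$.

Given $\sigma$, the process $(\varphi_u)$ is a Brownian motion with constant drift. So given $\varphi_t=a$ and $\varphi_\beta=b$,
it is a Brownian bridge with covariance $K$ on $[t,\beta]$. Denote the expectation for this bridge by $\E_t^{a,b}$, and let
\[
 \kappa(t)=\sup_{a,b\in\R^\Lambda}\big\|\E_t^{a,b}R_{t,\beta}\big\|.
\]
This function is bounded, since $\|\Gamma_u\|\le3X_u$. As $N_\beta$ depends only on $\varphi_\beta$, we obtain
$\|N_t\|_2\le\kappa(t)\,\E[\|N_\beta\|_2\mid\varphi_t]$. By Cauchy--Schwarz,
\[
 \frac{\|N_t\|_2^2}{F_t(\varphi_t)}\le\kappa(t)^2\,\E\Big[\frac{\|N_\beta\|_2^2}{F_\beta(\varphi_\beta)}\Bigm|\varphi_t\Big].
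\]
Together with \eqref{e:ent} and \eqref{e:product}, this yields
\begin{equation}\label{e:crit}
 \frac1{\gamma_{\beta,h}}\le\frac12+\frac32\int_0^\beta\kappa(t)^2\,dt.
\end{equation}

\emph{Step 3: the averaged flow.} Fix $t<\beta$ and $a,b$. Let $\bar\Gamma_u=\E_t^{a,b}\Gamma_u$, and define $\bar R_{t,u}$ by
$\partial_u\bar R_{t,u}=\bar R_{t,u}\bar\Gamma_u$ and $\bar R_{t,t}=\mathrm{Id}$.
Under the bridge, $\varphi_u$ is Gaussian with covariance $\tau K$, where
\[
 \frac1\tau=\frac1{u-t}+\frac1{\beta-u}.
\]
In particular $\tau\le u-t$, and Proposition~\ref{p:gauss} applies.
If $u\le2t+\delta$ or $u\ge\beta/2$, we use only $\|\bar\Gamma_u\|\le3X_u$. The integral of this bound over such $u\in[t,\beta]$ is at most
$6D\log2$. For the other $u$ we have $\tau\ge(u-t)/2\ge(u+\delta)/4$, and \eqref{e:mean} gives
\[
 \|\bar\Gamma_u\|\le\frac1{u-t}+\frac1{\beta-u}+\frac C{(u+\delta)^2}\int_t^u\eps_v\,dv.
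\]
Integrating over these $u$, and exchanging the two integrals in the last term, we obtain
\begin{equation}\label{e:Rbar}
 \|\bar R_{t,u}\|\le\exp\int_t^u\|\bar\Gamma_v\|\,dv\le C\,\frac{\omega(u)}{\omega(t)},\qquad
 \omega(u)=(u+\delta)\exp\Big(C\int_0^u\frac{\eps_v}{v+\delta}\,dv\Big).
\end{equation}

\emph{Step 4: fluctuations.} Differentiating $\bar R_{t,u}R_{u,\beta}$ in $u$ shows that
\[
 R_{t,\beta}=\bar R_{t,\beta}+\int_t^\beta\bar R_{t,u}(\Gamma_u-\bar\Gamma_u)R_{u,\beta}\,du.
\]
By the Markov property of the bridge, $\E_t^{a,b}[R_{u,\beta}\mid\varphi_u]=\E_u^{\varphi_u,b}R_{u,\beta}$, which has norm at most $\kappa(u)$.
For a unit vector $e$, the vector $\bar R_{t,u}^Te$ is deterministic, so \eqref{e:fluct} gives
\[
 \E_t^{a,b}\big\|(\Gamma_u-\bar\Gamma_u)\bar R_{t,u}^Te\big\|_2\le CX_u\sqrt{\eps_u}\,\|\bar R_{t,u}\|.
\]
Using \eqref{e:Rbar} and taking the supremum over $a,b$, we conclude that
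\[
 \omega(t)\kappa(t)\le C\omega(\beta)+C\int_t^\beta\frac{\sqrt{\eps_u}}{u+\delta}\,\omega(u)\kappa(u)\,du.
\]
By Gronwall's inequality,
\[
 \kappa(t)\le\frac{C\beta_*}{t+\delta}\exp\Big(C\int_0^\beta\frac{\eps_u+\sqrt{\eps_u}}{u+\delta}\,du\Big).
\]
Since $\delta\le\beta_*\le D$, inserting this in \eqref{e:crit} proves \eqref{e:main}.

Finally, assume $\|G_\beta\|_{(p)}\le B$. By Griffiths' inequality the same holds for $G_s$, $s\le\beta$.
Let $G^{(1)}$ consist of the entries of $G_s$ above $\bar\chi_s^{-1/(2p)}$, and $G^{(2)}$ of the others.
This gives $\eta_s\le2B^p\bar\chi_s^{-(2-p)/(4p)}$. The integral in \eqref{e:main} is then bounded in terms of $B$ and $p$,
and \eqref{e:mainp} follows.
\end{proof}

\subsection{Correlation inequalities in an arbitrary field}\label{s:corr}

Fix $s\ge0$ and write $G=G_s$, $\chi=\chi_s$. We regard the mean $m$ and covariance $\Sigma$ of $\mu_{s,g}$ as functions of
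$g\in\R^\Lambda$, and write $\partial_x=\partial/\partial g_x$. For a vector $b$, a dot denotes the derivative $\sum_yb_y\partial_y$.
Thus $\dot m_x=(\Sigma b)_x$, while $\ddot m_x$ and $\dddot m_x$ are the third and fourth cumulants
$\langle\sigma_x;(b,\sigma);(b,\sigma)\rangle$ and $\langle\sigma_x;(b,\sigma);(b,\sigma);(b,\sigma)\rangle$.

\begin{proposition}\label{p:tree}
Let $b\ge0$ and $\psi=Gb$. For every $g\in\R^\Lambda$ and $x\in\Lambda$,
\begin{equation}\label{e:tree}
 \dddot m_x\ge-2\sum_w\Sigma_{xw}\psi_w^3,\qquad
 |\ddot m_x|\le2\Big(\psi_x\sum_wG_{xw}\psi_w^3\Big)^{1/2}.
\end{equation}
If moreover $b\le1$, then for every $z\in\Lambda$, with $G^2$ the matrix square,
\begin{equation}\label{e:env}
 |\dot\Sigma_{xz}|\le L_{xz}:=\big(12\chi^{5/2}G_{xz}(G^2)_{xz}\big)^{1/2},\qquad\sum_zL_{xz}\le4\chi^{11/4}.
\end{equation}
\end{proposition}

At $g=0$, the first inequality is Aizenman's tree diagram bound \cite{Aiz} tested against $b$, with the same constant.
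The random current proof of that bound is not available for fields of both signs. We use instead the recursion behind Weitz's
self-avoiding walk tree \cite{Wei}, which was combined with \eqref{e:DSS} in a different way in \cite{PS24}.

\begin{proof}
The normalisation of $J$ plays no role here, so by continuity we may assume that $b>0$ and $sJ_{xy}>0$ for all $x\ne y$.
We will use the elementary inequality of Landau--Glaeser type
\begin{equation}\label{e:glaeser}
 0\le k\le U\ \text{ and }\ k''\ge-W\ \text{ on }\R\qquad\Longrightarrow\qquad(k')^2\le2UW.
\end{equation}
It follows from $U\ge k(r+r')\ge r'k'(r)-W(r')^2/2$ by optimising over $r'$.

\emph{The recursion.} For $x\in V\subset\Lambda$, let $\tanh H_x^V(g)$ be the mean of $\sigma_x$ in the model restricted to $V$,
and let $Z^V(g)$ be the partition function of that model. Enumerate $V'=V\setminus\{x\}$ as $y_1,\dots,y_l$ and put $j_i=sJ_{xy_i}$.
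With $j$ the field equal to $j_i$ at $y_i$, summing over $\sigma_x$ gives
$e^{2H_x^V}=e^{2g_x}Z^{V'}(g+j)/Z^{V'}(g-j)$. Changing $-j$ into $j$ one site at a time, we get
\begin{equation}\label{e:weitz}
 H_x^V(g)=g_x+\sum_{i=1}^l\Phi_{j_i}\big(H_{y_i}^{V'}(g+j^{(i)})\big),\qquad
 \Phi_j(u)=\frac12\log\frac{\cosh(u+j)}{\cosh(u-j)}.
\end{equation}
Here $j^{(i)}$ equals $j$ at $y_1,\dots,y_{i-1}$, vanishes at $y_i$, and equals $-j$ at the remaining sites. It does not depend on $g$.

By \eqref{e:weitz} and induction, $\partial_xH_x^V=1$ and $\partial_yH_x^V>0$ for $y\in V$, and these derivatives do not depend on $g_x$.
When $g_x$ is chosen so that $H_x^V=0$, the derivative $\partial_yH_x^V$ equals $\cov(\sigma_x,\sigma_y)$. Hence, by \eqref{e:DSS},
\begin{equation}\label{e:infl}
 0<\partial_yH_x^V\le G_{xy},\qquad0<\dot H_x^V\le\psi_x.
\end{equation}

Let $\Phi$ be either $\Phi_j$ with $j>0$, or $\tanh$. Then $\Phi'>0$ and $(\log\Phi')'=-(p_++p_-)$, where $p_\pm=\tanh(u\pm j)$,
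with $j=0$ in the case of $\tanh$. Therefore
\begin{equation}\label{e:Phi}
 |(\log\Phi')'|\le2,\qquad(\log\Phi')''\ge-2,\qquad
 S\Phi:=(\log\Phi')''-\tfrac12\big((\log\Phi')'\big)^2=-2+\tfrac12(p_+-p_-)^2\ge-2.
\end{equation}
The last quantity is the Schwarzian derivative of $\Phi$.

\emph{Proof of \eqref{e:tree}.} For a function $H$ of $g$ with $\dot H>0$, let $P[H]=\dddot H-\frac32\ddot H^2/\dot H$.
By Cauchy--Schwarz, $P$ is superadditive. The chain rule for the Schwarzian derivative reads
$P[\Phi(H)]=\Phi'(H)\big(P[H]+S\Phi(H)\dot H^3\big)$. We show by induction on $|V|$ that, for all $x\in V$ and all $g$,
\begin{equation}\label{e:indP}
 P[H_x^V]\ge-2\sum_{w\in V\setminus\{x\}}\psi_w^3\,\partial_wH_x^V,\qquad
 P[\Phi(H_x^V)]\ge-2\sum_{w\in V}\psi_w^3\,\partial_w\Phi(H_x^V).
\end{equation}
The first inequality implies the second, by the chain rule, \eqref{e:infl}, \eqref{e:Phi} and $\partial_xH_x^V=1$.
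The second inequality for $V'$ implies the first for $V$, by \eqref{e:weitz}, superadditivity and $P[g_x]=0$.
For $V=\{x\}$ the first is trivial. This proves \eqref{e:indP}.

Taking $V=\Lambda$ and $\Phi=\tanh$ gives the first bound in \eqref{e:tree}, since $\dddot m_x\ge P[m_x]$.
Now apply \eqref{e:glaeser} to $r\mapsto\dot m_x(g+rb)$, with $U=\psi_x$ and $W=2\sum_wG_{xw}\psi_w^3$. This gives the second bound.
By \eqref{e:infl} and \eqref{e:indP}, the same argument bounds $|\ddot H_x^V|$ by the same quantity.

\emph{Proof of \eqref{e:env}.} Let $b\le1$. Then $\psi\le\chi$, so $(\dot H_x^V)^2+|\ddot H_x^V|\le M:=3\chi^{5/2}$.
By \eqref{e:Phi}, the second derivative of $\log\Phi'(H_x^V)$ in the direction $b$ is at least $-2M$.
For a function $I>0$, let $Q[I]=\ddot I-\dot I^2/I$, which is $I$ times the second derivative of $\log I$.
This operation is also superadditive. By \eqref{e:infl}, for $z\in V$,
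\[
 Q[\partial_z\Phi(H_x^V)]\ge\Phi'(H_x^V)\big(Q[\partial_zH_x^V]-2MG_{xz}\big).
\]
The same induction as before now gives, for $x,z\in V$,
\[
 Q[\partial_zH_x^V]\ge-2M\sum_{w\in V\setminus\{x\}}G_{wz}\,\partial_wH_x^V,\qquad
 Q[\partial_z\Phi(H_x^V)]\ge-2M\sum_{w\in V}G_{wz}\,\partial_w\Phi(H_x^V).
\]
Indeed, the first inequality implies the second by the previous display. The first is trivial for $z=x$, and for $z\ne x$ it follows
from \eqref{e:weitz} and the second inequality for $V'$.
Taking $V=\Lambda$ and $\Phi=\tanh$, we get $\ddot\Sigma_{xz}\ge-2M(G^2)_{xz}$.
Since $0\le\Sigma_{xz}\le G_{xz}$, \eqref{e:glaeser} gives $|\dot\Sigma_{xz}|\le L_{xz}$. The bound on $\sum_zL_{xz}$ is Cauchy--Schwarz.
\end{proof}

We will use Proposition~\ref{p:tree} in the following form. Here $|a|$ is the vector with entries $|a_z|$.

\begin{lemma}\label{l:f}
Let $x\in\Lambda$, $b\in[-1,1]^\Lambda$ and $f(g)=(\Sigma(g)b)_x$. Then
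\begin{equation}\label{e:f12}
 |\partial_zf|\le2\chi,\qquad\sum_z\sup_{g,w}|\partial_w\partial_zf(g)|\le24\chi^{11/4}.
\end{equation}
Moreover, for random vectors $g$ and $a$ with any joint law,
\begin{equation}\label{e:f3}
 \E\big|(a,\nabla f(g))\big|\le48\chi^{3/2}\max_w\big\|(G|a|)_w\big\|_{L^3}.
\end{equation}
\end{lemma}

\begin{proof}
Let only $g_w$ vary. Then $m_w$ covers $(-1,1)$, and every moment of $\sigma$ is affine in $m_w$.
So a cumulant of order $k$ is a polynomial of degree at most $k$ in $m_w$, and $\partial_w=(1-m_w^2)\,d/dm_w$.
Bernstein's inequality states that $\sqrt{1-u^2}\,|p'(u)|\le k\sup_{[-1,1]}|p|$ for such a polynomial $p$.
It gives $|\partial_z\Sigma_{xy}|\le2G_{xy}$, and hence the first bound.
Next, $\partial_zf=\sum_yb_y\partial_y\Sigma_{xz}$ is a third cumulant. It is bounded by $2L_{xz}$, by \eqref{e:env} applied to the
positive and negative parts of $b$. Thus $|\partial_w\partial_zf|\le6L_{xz}$, which gives the second bound.

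The expression $T(a,b)=(a,\nabla f)=\sum_{y,z}a_zb_y\partial_z\partial_ym_x$ is a symmetric bilinear form.
The bound on $|T(b,b)|$ in \eqref{e:tree} is increasing in $b\ge0$. Splitting $a$ and $b$ into positive and negative parts and polarising,
we get
\[
 |T(a,b)|\le12\Big(\psi_x\sum_wG_{xw}\psi_w^3\Big)^{1/2},\qquad\psi=G(|a|+|b|).
\]
By homogeneity in $a$, we may assume that the maximum in \eqref{e:f3} equals $\chi$. Then $\|\psi_w\|_{L^3}\le2\chi$ for all $w$,
and Cauchy--Schwarz gives $\E|T(a,b)|\le12(2\chi\cdot8\chi^4)^{1/2}=48\chi^{5/2}$.
\end{proof}

\subsection{Proof of Proposition~\ref{p:gauss}}\label{s:gauss}

Write $X=X_t$, $\eps=\eps_t$ and $G=G_{\beta-t}$, and let $G^{(1)},G^{(2)}$ attain the minimum in \eqref{e:eta}.
Set $\varphi=g+\xi$, $m=m_t(\varphi)$ and $\Sigma=\Sigma_t(\varphi)$. Note that $\chi_{\beta-t}\le X$ and $\tau\le D/X$.
We bound symmetric matrices $M$ by
\begin{equation}\label{e:schur}
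 \|M\|\le\|M\|_{(1)}=\max_x\max_{b\in[-1,1]^\Lambda}|(Mb)_x|.
\end{equation}
Throughout, $f=(\Sigma_t(\cdot)b)_x$ with $x\in\Lambda$ and $b\in[-1,1]^\Lambda$ arbitrary.

\begin{proof}[Proof of \eqref{e:fluct}]
Let $\|a\|_2=1$. Write $a=a'+a''$, where $a'$ consists of the entries of modulus larger than $X^{-1/4}$.
Then $\|a'\|_1\le X^{1/4}$, and $G|a''|\le\eps$ by \eqref{e:eta}. By Lemma~\ref{l:f},
\[
 |(a,\nabla f)|\le2X^{5/4}+48X^{3/2}\eps\le50X^{3/2}\eps.
\]
The Gaussian Poincar\'e inequality therefore gives $\var f(\varphi)\le3\tau(50X^{3/2}\eps)^2\le CX^2\eps^2$.
Since $|\Sigma_{xy}-\E\Sigma_{xy}|\le G_{xy}$,
\[
 \big|\big(\E[(\Sigma-\E\Sigma)^2]\,b\big)_x\big|\le\sum_yG_{xy}\,\E\big|((\Sigma-\E\Sigma)b)_y\big|\le CX^2\eps.
\]
By \eqref{e:schur}, $\|\E[(\Sigma-\E\Sigma)^2]\|\le CX^2\eps$. As $\|K\|\le3$, this implies \eqref{e:fluct}.
\end{proof}

\begin{proof}[Proof of \eqref{e:mean}]
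We first show that
\begin{equation}\label{e:Y}
 Y:=\sum_z\E\big[(Km-\E Km)_z\,\partial_z\Sigma_t(\varphi)\big]\qquad\text{satisfies}\qquad\|Y\|\le CX^2\eps.
\end{equation}
Let $\xi'$ be an independent copy of $\xi$, and let $\varphi^\theta=g+\theta\xi+\sqrt{1-\theta^2}\,\xi'$.
The Gaussian interpolation formula for covariances gives
\begin{equation}\label{e:interp}
 (Yb)_x=\sum_z\cov\big((Km)_z,\partial_zf(\varphi)\big)
 =\tau\int_0^1\E\sum_{z,w}(K\Sigma K)_{zw}\,\partial_w\partial_zf(\varphi^\theta)\,d\theta.
\end{equation}
Split $\Sigma=\Sigma^{(1)}+\Sigma^{(2)}$, where $\Sigma^{(1)}$ is the entrywise minimum of $\Sigma$ and $G^{(1)}$.
Then $0\le\Sigma^{(i)}\le G^{(i)}$ for $i=1,2$.

The row sums of $K\Sigma^{(1)}K$ are at most $9X^{1/4}\eps$. By \eqref{e:f12}, the contribution of $\Sigma^{(1)}$ to \eqref{e:interp}
is at most $\tau\cdot9X^{1/4}\eps\cdot24X^{11/4}\le CX^2\eps$ in modulus.

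The matrix $\Sigma^{(2)}$ does not depend on $\xi'$. By Gaussian integration by parts in $\xi'$, its contribution equals
\[
 \int_0^1\E\big(a,\nabla f(\varphi^\theta)\big)\,\frac{d\theta}{\sqrt{1-\theta^2}},\qquad a=K\Sigma^{(2)}\xi'.
\]
The rows of $K\Sigma^{(2)}$ have $\ell^2$ norm at most $3\eps$. So, given $\xi$, each $a_z$ is centred Gaussian with variance at most
$27\tau\eps^2$, and $\|(G|a|)_w\|_{L^3}\le CX\sqrt\tau\,\eps$. By \eqref{e:f3}, this contribution is at most
$CX^{5/2}\sqrt\tau\,\eps\le CX^2\eps$ in modulus. As $Y$ is symmetric, \eqref{e:Y} follows from \eqref{e:schur}.

We now let the variance of the field grow together with the time parameter. For $r\in[0,\tau]$, put $v=t-\tau+r$, so that $r\le v$,
and let $\xi_r$ be centred Gaussian with covariance $rK$. Define $g_r$ by
\[
 \frac{dg_r}{dr}=K\,\E\,m_v(g_r+\xi_r),\qquad g_\tau=g.
\]
The right-hand side is bounded, continuous and Lipschitz in $g_r$, so the solution exists on $[0,\tau]$.
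By the heat equation and the last identity in \eqref{e:pde},
\[
 \frac d{dr}\E\,\Sigma_v(g_r+\xi_r)=-\E\big[(\Sigma_vK\Sigma_v)(g_r+\xi_r)\big]-Y_r,
\]
where $Y_r$ is the matrix in \eqref{e:Y} with $(t,\tau,g)$ replaced by $(v,r,g_r)$.
For a unit vector $e$, let $q(r)=(e,\E\,\Gamma_v(g_r+\xi_r)e)$. Since $(e,\E[\Gamma_v^2]e)\ge q^2$, we get
$q'\le-q^2+CX_v^2\eps_v$. Using $rX_v\le D$,
\[
 (r^2q)'\le2rq-r^2q^2+C\eps_v\le1+C\eps_v.
\]
Integrating over $[0,\tau]$ bounds $q(\tau)=(e,\E\Gamma\,e)$ by the right-hand side of \eqref{e:mean}.
Since $\E\Gamma$ is positive semidefinite, this proves \eqref{e:mean}.
\end{proof}

\subsection{Proofs of the corollaries}

Both proofs use Lebowitz's inequality \cite{Leb}, in the form
\begin{equation}\label{e:leb}
 \partial_sG_s\le G_sJG_s.
\end{equation}

\begin{proof}[Proof of Corollary~\ref{c:Zd}]
In $d>4$, the infinite-volume susceptibility is at most $C/(\beta_c-s)$ for $s<\beta_c$ \cite{Aiz,AG}.
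The infinite-volume critical two-point function is bounded above and below by multiples of $(1+|x-y|)^{2-d}$, see \cite{FSS,DCP}.
By Griffiths' inequality, the two upper bounds hold on $\Lambda$ for $s\le\beta_c$. Therefore
\[
 \chi_s\le C\min\{(\beta_c-s)^{-1},L^2\},\qquad\|G_s\|_{(p)}\le C(p)\quad\text{for }p>\tfrac d{d-2}.
\]
So \eqref{e:MF} holds with $\beta_*=\beta_c+L^{-2}$ and $D=D(d)$. Since $d/(d-2)<2$, \eqref{e:mainp} gives the lower bound on
$\gamma_{\beta,h}$.

Now let $\Lambda$ be a cube. Given the two-sided bound above, \cite[Theorem~1]{CJN} provides $M=M(d)$ such that the critical
two-point function of $[-Mk,Mk]^d$ with free boundary condition is at least $c|x-y|^{2-d}$ for all distinct $x,y\in[-k,k]^d$.
Testing against the indicator function of an inner cube gives $\|G_{\beta_c}\|\ge cL^2$.
Applying \eqref{e:leb} to a nonnegative top eigenvector gives $\partial_s\|G_s\|\le\|G_s\|^2$ for almost every $s$. Hence
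\[
 \|G_\beta\|^{-1}\le\|G_{\beta_c}\|^{-1}+\beta_c-\beta\le CL^{-2}+\beta_c-\beta,
\]
and \eqref{e:lower} gives the upper bound. The spectral gap is at least $\gamma_{\beta,h}$, and it also satisfies \eqref{e:lower}.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{c:exp}]
Here constants depend on $\Delta$ and $\rho$. Let $A_k(x,y)$ be the number of non-backtracking walks of length $k$ from $x$ to $y$,
and let $\vartheta=\tanh(s/\Delta)$. Then $(\Delta-1)\vartheta\le1-c(\beta_c-s)$ for $s\le\beta_c$.
Fisher's bound \cite{Fis} by self-avoiding walks implies $G_s\le\sum_k\vartheta^kA_k$.
As $\|A_k\|_{(1)}\le2(\Delta-1)^k$, we get $\chi_s\le C/(\beta_c-s)$.
Pei \cite[Theorem~1.1]{Pei} proved that $\chi_s\le17\sqrt n$ for $s\le\beta_c$ on every graph of maximal degree $\Delta$.
Thus \eqref{e:MF} holds with $\beta_*=\beta_c+n^{-1/2}$.

We have $A_{k+1}=AA_k-(\Delta-1)A_{k-1}$ for $k\ge2$. If $|\lambda|\le\Delta-\rho$, both roots of $z^2-\lambda z+\Delta-1$ have modulus
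at most $(\Delta-1)e^{-c}$. Treating the constant eigenvector separately, we obtain
\[
 \|A_k\|_{(2)}\le C(\Delta-1)^k\big(n^{-1/2}+e^{-ck}\big).
\]
Split the sum over $k$ at $\lceil\bar\chi_s^{1/8}\rceil$ to define $G^{(1)}$ and $G^{(2)}$. This gives, for $s<\beta_c$,
\[
 \eta_s\le C\bar\chi_s^{-1/8}+\frac{Cn^{-1/2}}{\beta_c-s},\qquad\|G_s\|_{(2)}\le C+\frac{Cn^{-1/2}}{\beta_c-s}.
\]
By the first bound, the range $s\le s_0:=\beta_c-n^{-1/2}$ contributes at most $C$ to the integral in \eqref{e:main}.
By \eqref{e:leb}, $\partial_s\log\|G_s(x,\cdot)\|_2\le\chi_s\le17\sqrt n$. So for $s\in[s_0,\beta_c]$ we have
$\eta_s\le\|G_s\|_{(2)}\le e^{17}\|G_{s_0}\|_{(2)}\le C$, and this range also contributes at most $C$.
The claim follows from Theorem~\ref{t:main}.
\end{proof}

\end{document}
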